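\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{formula}{}[section]
\newtheorem{propos}[formula]{Proposition}
\newtheorem{corollary}[formula]{Corollary}
\newtheorem{lemma}[formula]{Lemma}
\newtheorem{theorem}[formula]{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[formula]{Definition}
\newtheorem{example}[formula]{Example}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newcommand{\g}{\mathfrak g}
\newcommand{\K}{\mathbb K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}

\title[Nilpotent Lie algebras with few relations]{Nilpotent Lie algebras with few relations: a converse to the Golod--Shafarevich theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By the Golod--Shafarevich theorem, a graded Lie algebra with $d$ generators and $r_k$ relations of degree $k$ can be nilpotent only if $\sum_k r_k/h^{k-1}>d-h$ for all real $h>1$. We construct such a nilpotent Lie algebra, over any infinite field, whenever
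$$
\sum_k\left\lfloor r_k/h^{k-1}\right\rfloor>d-h,\qquad h=1,\dots,d.
$$
The construction shows that the Golod--Shafarevich inequality is asymptotically sharp, for relations of any prescribed degrees, for Lie algebras, associative algebras and finite $p$-groups. We also disprove a conjecture of Freedman, Hain and Teichner on nilpotent groups with $b_1=b_2=2$.
\end{abstract}

\maketitle

\section*{Introduction}

A finite $p$-group cannot be defined by few relations. This discovery of Golod and Shafarevich \cite{GS} solved the class field tower problem. In the form due to Gasch\"utz and Vinberg \cite{Vi}, it says that a finite $p$-group with $d$ generators needs more than $d^2/4$ relations. Deeper relations are less effective. Koch \cite{Ko1} showed that if all relators lie in the $m$-th term of the Zassenhaus filtration and $d\ge3$, then their number $r$ satisfies
\begin{equation}\label{koch}
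r>c_md^m,\qquad c_m=\frac{(m-1)^{m-1}}{m^m}.
\end{equation}
The same estimate holds for finite-dimensional graded Lie algebras and associative algebras. Freedman, Hain and Teichner \cite{FHT} proved it for the rational Betti numbers $d=b_1$, $r=b_2$ of nilpotent groups and applied it to three-manifolds. A survey of the subject is given in \cite{Er}.

Is the constant $c_m$ best possible? For $m=2$ the answer is known. Kostrikin \cite{Kos} found finite $p$-groups with about $d^2/3$ relations. Wisliceny reached $d^2/4+O(d)$, first for Lie algebras and $p$-groups \cite{Wi1} and then for associative algebras \cite{Wi2}; see also \cite{IS}. For $m\ge3$ the question has, as far as we know, remained open. We answer it affirmatively for every $m$, and we treat relations of mixed degrees as well.

A second question concerns the smallest number of generators. Suppose that a nilpotent group $G$ has $b_1=b_2=2$ and that $G/\gamma_mG$ is free nilpotent of class $m-1$. Then \eqref{koch} allows only $m\le4$, and the Heisenberg group realizes $m=3$. Freedman, Hain and Teichner conjectured that $m=4$ does not occur; see \cite[Section 3]{Hi}. Hillman \cite[Theorem 4]{Hi} has recently shown that a group of this kind cannot have a presentation with two generators and two relations. We show that the conjecture itself is false.

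Our starting point is Millionshchikov's classification of narrow Carnot algebras \cite{Mi}. There every algebra is grown by successive graded central extensions, and one determines where the process stops. We use this idea twice. For two generators we run the process directly, on a perturbation of the relations of the algebra $\mathfrak n_1$ from his list. For many generators the individual extensions are too large to compute. We then move along a one-parameter family of filtrations and follow an ideal of the associated graded algebra. At each step this ideal is a central extension of an algebra already known to be nilpotent, and after finitely many steps it is the whole algebra.

Two other ingredients have predecessors. Relations that tie together monomials whose indices span disjoint intervals were used in degree two by Wisliceny \cite{Wi1,Wi2}. Our relations generalize his, and for $m=2$ we recover his asymptotics. Words consisting of one letter from a set followed by several letters from its complement are standard examples of strongly free sets in the sense of Anick \cite{An}.

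Section \ref{s1} collects the known facts that we need. The relations are defined in Section \ref{s2}, and nilpotency is proved in Section \ref{s3}. Sections \ref{s4}--\ref{s6} contain the three main results.

\smallskip
{\bf Theorem \ref{main}.} {\it If $\sum_k\lfloor r_k/h^{k-1}\rfloor>d-h$ for $h=1,\dots,d$, then over every infinite field there is a Carnot algebra with $d$ generators and at most $r_k$ defining relations of degree $k$ for each $k$.} Without the integer parts, this is the inequality of Golod and Shafarevich.

\smallskip
{\bf Theorem \ref{asymp}.} {\it Carnot algebras, finite-dimensional graded associative algebras and finite $p$-groups with $d$ generators and at most $\rho_kd^k$ relations of degree $k$, $2\le k\le m$, exist for all large $d$ if and only if $1-t+\sum_k\rho_kt^k>0$ for all $t>0$.} In particular, the constant in \eqref{koch} is best possible for all $m$ and $p$.

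\smallskip
{\bf Theorem \ref{fht}.} {\it There is a finitely generated torsion-free nilpotent group $G$ with $b_1(G)=b_2(G)=2$ such that $G/\gamma_4G$ is free nilpotent of rank two and class three.}

\smallskip
The Appendix contains the table of central extensions used in the last theorem.

\section{Graded Lie algebras and their defining relations}\label{s1}

Let $\cL$ be the free Lie algebra on a finite set of generators, and let $\cL^m$ be the terms of its lower central series. A \emph{commutator} is any bracketed product of generators, and its \emph{degree} is the number of factors. We write $[y_1,y_2,\dots,y_n]=[[y_1,\dots,y_{n-1}],y_n]$. A \emph{relation of degree $k$} is a linear combination of commutators of degree $k$.

\begin{definition}
A \emph{Carnot algebra} is a finite-dimensional graded Lie algebra $\g=\oplus_{n\ge1}\g_n$ generated by $\g_1$.
\end{definition}

Thus a quotient of $\cL$ by homogeneous relations is a Carnot algebra as soon as one of its components $\g_n$ vanishes.

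\begin{lemma}\label{rewrite}
Let the generators be divided into low and high ones, and let $u$ be a commutator.

1) If the generator $x$ occurs in $u$, then $u$ is an integral combination of commutators $[x,y_1,\dots,y_n]$ with the same factors as $u$.

2) If a low generator occurs in $u$, then $u$ is an integral combination of commutators $[z_1,\dots,z_l]$ with the same factors as $u$, where each $z_j$ has the form $[x,y_1,\dots,y_n]$, $n\ge0$, with $x$ low and $y_1,\dots,y_n$ high.
\end{lemma}

\begin{proof}
In the free Lie ring, the span of the commutators $[x,y_1,\dots,y_n]$ is stable under bracketing with any generator. So it is the ideal generated by $x$. For the same reason the subring generated by the elements $z_j$ is the ideal generated by the low generators. It remains to take multihomogeneous components.
\end{proof}

For a group or pro-$p$ group $G$ we denote the lower central series by $\gamma_kG$. The Zassenhaus filtration of a pro-$p$ group is $D_kG=\prod_{ip^j\ge k}(\gamma_iG)^{p^j}$. A \emph{relation of degree $k$} in a pro-$p$ presentation is a relator lying in the subgroup $D_k$ of the free pro-$p$ group. Each relator is counted in one degree only.

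\begin{theorem}[\cite{GS,Vi,Ko1}; see \cite{Er} and {\cite[Section 7.7]{Ko2}}]\label{gs}
Suppose that a Carnot algebra, a finite-dimensional graded associative algebra or a finite $p$-group is defined by $d$ generators and at most $r_k$ relations of degree $k$, $2\le k\le m$. Then
\begin{equation}\label{gsineq}
1-dt+\sum_{k=2}^m r_kt^k>0,\qquad 0<t<1.
\end{equation}
\end{theorem}

For a Lie algebra this is the Golod--Shafarevich inequality for the enveloping algebra, whose Hilbert series converges for $t<1$. With $t=1/h$ the inequality \eqref{gsineq} reads $\sum_k r_k/h^{k-1}>d-h$.

Let $F_d$ be the free group of rank $d$, and put $b_i(G)=\dim H_i(G;\mathbb Q)$.

\begin{propos}\label{groups}
Let $\g=\cL/R$ be a nilpotent Lie algebra over $\mathbb Q$ with generators $x_1,\dots,x_d$, where $R\subset\cL^m$ and $m\ge2$. Then there is a finitely generated torsion-free nilpotent group $G$ with
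$$
G/\gamma_mG\cong F_d/\gamma_mF_d,\qquad b_1(G)=d,\qquad b_2(G)=\dim R/[\cL,R].
$$
\end{propos}

\begin{proof}
Let $G$ be the subgroup of $\exp\g$ generated by the elements $\exp x_i$. Its Malcev Lie algebra is $\g$. By Nomizu's theorem \cite{No}, $G$ and $\g$ have the same Betti numbers, and $H_2(\g)=R/[\cL,R]$ by Hopf's formula. The composite $F_d/\gamma_mF_d\to G/\gamma_mG\to\exp(\cL/\cL^m)$ is the embedding of a free nilpotent group in its Malcev completion. Hence the first map, which is onto, is an isomorphism.
\end{proof}

\section{Chains of intervals and two families of algebras}\label{s2}

In this section and the next we fix integers $q\ge1$, $m\ge2$ and $r_2,\dots,r_m\ge0$ such that
\begin{equation}\label{cond}
\sum_{k=2}^m\left\lfloor\frac{r_k}{h^{k-1}}\right\rfloor>q-h,\qquad h=1,\dots,q.
\end{equation}

\begin{lemma}\label{kappa}
There is a function $\kappa\colon\{1,\dots,q\}\to\{2,\dots,m\}$ such that
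$$
\#\{a\le i:\kappa(a)=k\}\cdot(q-i+1)^{k-1}\le r_k,\qquad 1\le i\le q,\quad 2\le k\le m.
$$
\end{lemma}

\begin{proof}
Put $Q_k(i)=\lfloor r_k/(q-i+1)^{k-1}\rfloor$. These numbers do not decrease with $i$, and $\sum_kQ_k(i)\ge i$ by \eqref{cond}. Once $\kappa(1),\dots,\kappa(i-1)$ are chosen, some value $k$ has therefore been used fewer than $Q_k(i)$ times. Take it as $\kappa(i)$.
\end{proof}

\begin{definition}
A \emph{shape of degree $k$} is a sequence $\sigma=(a;b_1,\dots,b_{k-1})$ of integers from $\{1,\dots,q\}$ with $\kappa(a)=k$ and $a\le b_j$ for all $j$. Its \emph{interval} is $J_\sigma=[a,\min_jb_j]\subset\mathbb R$. A \emph{chain} is a set of shapes of the same degree with pairwise disjoint intervals.
\end{definition}

\begin{lemma}\label{chains}
The shapes of degree $k$ can be partitioned into at most $r_k$ chains.
\end{lemma}

\begin{proof}
By Lemma \ref{kappa}, each integer lies in the intervals of at most $r_k$ shapes of degree $k$. Distribute the shapes among $r_k$ sets in order of increasing $a$. An earlier interval that meets the current one contains its left endpoint. So at most $r_k-1$ of the sets are forbidden at each step.
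\end{proof}

We fix $\kappa$ and these partitions. Let $\K$ be any field, and put $\cO=\K[[\tau]]$. The following algebras are taken over the field $\K((\tau))$.

\begin{definition}\label{first}
The Lie algebra $\g^\tau$ has generators $x_1,\dots,x_q$ and, for each chain $C$, the relation
\begin{equation}\label{rel1}
\sum_{(a;b_1,\dots,b_{k-1})\in C}\tau^a\,[x_a,x_{b_1},\dots,x_{b_{k-1}}]=0.
\end{equation}
\end{definition}

\begin{example}
Let $q=4$, $m=2$, $r_2=6$. Shapes are determined by their intervals, and one may take the chains
\begin{gather*}
\{[1,2],[3,4]\},\quad\{[1,3],[4,4]\},\quad\{[1,1],[2,4]\},\\
\{[1,4]\},\quad\{[2,3]\},\quad\{[2,2],[3,3]\}.
\end{gather*}
Then $[x_1,x_2]=-\tau^2[x_3,x_4]$, and all other pairs of generators commute. This is the five-dimensional Heisenberg algebra.
\end{example}

A finite field may contain no suitable value of $\tau$. In the second family, multiplication by $\tau$ is replaced by a shift of an additional index.

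\begin{definition}\label{second}
For $N\ge1$ the Lie algebra $\g^{(N)}$ has generators $x_{a,c}$, where $1\le a\le q$ and $1\le c\le N$. We put $x_{a,c}=0$ for all other integers $c$. The relations are
\begin{equation}\label{rel2}
\sum_{(a;b_1,\dots,b_{k-1})\in C}[x_{a,c+a},x_{b_1,c_1},\dots,x_{b_{k-1},c_{k-1}}]=0,
\end{equation}
one for each chain $C$ and each choice of $1-q\le c\le N-1$ and $1\le c_1,\dots,c_{k-1}\le N$.
\end{definition}

The algebra $\g^\tau$ has at most $r_k$ relations of degree $k$, and $\g^{(N)}$ has at most $r_k(N+q)^k$. Replacing each commutator in \eqref{rel1} and \eqref{rel2} by the product of its factors, in the same order, we obtain associative algebras $A^\tau$ and $A^{(N)}$.

\section{Weight filtrations and central extensions}\label{s3}

Let $\g$ be either $\g^\tau$ or $\g^{(N)}$. The \emph{level} of a generator is its first index: $\ell(x_a)=\ell(x_{a,c})=a$. Write $s_+=\max(s,0)$. For real $\theta\in[1,q]$ define the weights
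$$
w_\theta(x_a)=-(\theta-a)_+,\qquad w_\theta(x_{a,c})=-(\theta-a)_+-c.
$$
The weight of a commutator is the sum of the weights of its factors. A \emph{term} is an expression $\tau^eu$, where $e\in\mathbb Z$ and $u$ is a commutator; its weight is $w_\theta(u)-e$. Terms in the associative algebras are defined in the same way, with words in place of commutators.

For $s\in\mathbb R$ let $\g(\theta,s)\subset\g$ be the $\cO$-span of the terms of weight at most $s$. Then
$$
[\g(\theta,s),\g(\theta,s')]\subset\g(\theta,s+s'),\qquad \tau\g(\theta,s)=\g(\theta,s-1).
$$
The degree $n$ part $\g_n(\theta,s)$ is a finitely generated $\cO$-module which spans $\g_n$. In any bounded interval, the weights of the terms of degree $n$ take only finitely many values.

\begin{lemma}\label{leading}
Let $x,y_1,\dots,y_{k-1}$ be generators with $k=\kappa(\ell(x))$ and $\ell(x)\le\theta\le\ell(y_j)$ for all $j$. Then $u=[x,y_1,\dots,y_{k-1}]$ is equal in $\g$ to an integral combination of terms of degree $k$ and weight at most $w_\theta(u)-1$. The same holds for the word $xy_1\cdots y_{k-1}$ in the associative algebra.
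\end{lemma}

\begin{proof}
For a shape $\sigma=(a;b_1,\dots,b_{k-1})$ put
$$
\psi_\sigma(\theta)=\theta-a-(\theta-a)_+-\sum_j(\theta-b_j)_+.
$$
This function vanishes on $J_\sigma$ and satisfies $\psi_\sigma(\theta)\le-\operatorname{dist}(\theta,J_\sigma)$ everywhere. The summand indexed by $\sigma$ has weight $\psi_\sigma(\theta)-\theta$ in \eqref{rel1} and weight $\psi_\sigma(\theta)-\theta-c-\sum_jc_j$ in \eqref{rel2}. In both cases this is $\psi_\sigma(\theta)$ plus a number that depends only on $\theta$ and on the relation.

The levels of $x,y_1,\dots,y_{k-1}$ form a shape $\sigma$ with $\theta\in J_\sigma$. Up to a power of $\tau$, the commutator $u$ is the summand indexed by $\sigma$ in one of the relations. The other intervals of that chain have integer endpoints and do not meet $J_\sigma$. So their distance from $\theta$ is at least $1$, and the relation gives the required expression for $u$.
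\end{proof}

Since $\kappa\le m$, we obtain for every $n\ge m-1$
\begin{equation}\label{R}
u=[x,y_1,\dots,y_n]\in\g(\theta,w_\theta(u)-1)\quad\text{if }\ell(x)\le\theta\le\ell(y_j)\text{ for all }j.
\end{equation}

\begin{definition}
A commutator $u$ is \emph{$\theta$-reducible} if $u\in\g(\theta,s)$ for some $s<w_\theta(u)$. We say that $P(i,\theta,n)$ holds if every commutator of degree $n$ that contains a generator of level at most $i$ is $\theta$-reducible.
\end{definition}

By the first part of Lemma \ref{rewrite}, $P(i,\theta,n)$ implies $P(i,\theta,n')$ for all $n'\ge n$.

The property $P$ gives no control of the amount by which the weight drops, so a small change of $\theta$ may destroy it. The next lemma restores a drop of $1$ at the price of one central extension.

\begin{lemma}\label{central}
Let $1\le i<q$, $\theta\in[i,i+1]$ and $n\ge m$, and suppose that $P(i,\theta,n)$ holds. Then every commutator $u$ of degree $n+m-1$ that contains a generator of level at most $i$ lies in $\g(\theta,w_\theta(u)-1)$.
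\end{lemma}

\begin{proof}
Call a generator low if its level is at most $i$, and high otherwise. Consider the Lie algebra over $\K$
$$
\mathfrak r=\bigoplus_{s\in\mathbb R}\g(\theta,s)/\g(\theta,s-1),
$$
which is also graded by degree. A term of weight $w$ has a class in every summand with $s\ge w$. Let $\mathfrak i\subset\mathfrak r$ be the ideal spanned by the classes of the terms that contain a low generator. Let $\mathfrak h$ be spanned by the classes of the terms of degree at least $m-1$ that contain only high generators. We have to show that $\mathfrak i$ vanishes in degree $n+m-1$.

By the second part of Lemma \ref{rewrite}, the Lie algebra $\mathfrak i$ is generated by the classes of the terms $\tau^ez$, where $z=[x,y_1,\dots,y_l]$ with $x$ low and all $y_j$ high. By \eqref{R} these classes vanish for $l\ge m-1$. Thus $\mathfrak i$ is generated by elements of degree at most $m-1$.

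Let $v$ be a commutator of degree at least $m-1$ in the high generators. By the Jacobi identity, $[z,v]$ is an integral combination of commutators $[z,y'_1,y'_2,\dots]$, where the $y'_j$ are the factors of $v$ in some order. All classes of these commutators vanish by \eqref{R}. Hence $\mathfrak h$ commutes with the generators of $\mathfrak i$, and
$$
0\longrightarrow\mathfrak i\cap\mathfrak h\longrightarrow\mathfrak i\longrightarrow\mathfrak i/(\mathfrak i\cap\mathfrak h)\longrightarrow0
$$
is a central extension.

The quotient vanishes in all degrees $n'\ge n$. Indeed, by $P(i,\theta,n')$ any term of degree $n'$ that contains a low generator is an $\cO$-combination of terms of smaller weight. Only finitely many weights lie in $(s-1,s]$. So after finitely many such replacements, an element of $\g_{n'}(\theta,s)$ becomes, modulo $\g_{n'}(\theta,s-1)$, a combination of terms of weight at most $s$ in the high generators.

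Therefore all elements of $\mathfrak i$ of degree at least $n$ are central in $\mathfrak i$. The component of $\mathfrak i$ of degree $n+m-1$ is spanned by brackets of such elements with generators of $\mathfrak i$, so it is zero.
\end{proof}

\begin{propos}\label{nilp}
The Lie algebras $\g^\tau$ and $\g^{(N)}$ are finite-dimensional.
\end{propos}

\begin{proof}
We prove by induction on $i$ that $P(i,i,n)$ holds for some $n\ge m$. The property $P(1,1,m)$ follows from Lemma \ref{rewrite} and \eqref{R}.

Let $i\le\theta\le\theta'\le i+1\le q$, $n\ge m$ and $n'=n+m-1$. We claim that
\begin{equation}\label{step}
P(i,\theta,n)\Longrightarrow P(i,\theta',n')\qquad\text{if }\theta'-\theta<1/n'.
\end{equation}
When $\theta$ is replaced by $\theta'$, no weight increases, and the weight of a commutator of degree $n'$ decreases by less than $1$. So a commutator $u$ as in Lemma \ref{central} lies in $\g(\theta',w_\theta(u)-1)$, and $w_\theta(u)-1<w_{\theta'}(u)$. This proves \eqref{step}.

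Start from $P(i,i,n)$ and apply \eqref{step} repeatedly. At the $j$-th step we may increase $\theta$ by any amount up to $\frac1{2(n+j(m-1))}$. The sum of these numbers diverges, so after finitely many steps we obtain $P(i,i+1,n_1)$ for some $n_1\ge m$. A commutator of degree $n_1$ whose smallest level is exactly $i+1$ is $(i+1)$-reducible by Lemma \ref{rewrite} and \eqref{R}. Hence $P(i+1,i+1,n_1)$ holds, and the induction is complete.

For $i=q$ we find an $n$ such that all commutators of degree $n$ are $q$-reducible. It follows that $\g_n(q,0)=\g_n(q,-1)=\tau\g_n(q,0)$. By Nakayama's lemma $\g_n(q,0)=0$, and so $\g_n=0$.
\end{proof}

The associative case is simpler, because $\theta$ can be allowed to vary along the word. A moving threshold of this kind is familiar from extremal examples for the Lov\'asz local lemma, cf.\ \cite{Sh}.

\begin{propos}\label{assoc}
The associative algebras $A^\tau$ and $A^{(N)}$ are finite-dimensional.
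\end{propos}

\begin{proof}
Choose $n\ge m$ and numbers $q=\theta_1\ge\theta_2\ge\dots\ge\theta_n$ such that $\theta_j-\theta_{j+1}\le1/(4m^2)$ and $\theta_j=1$ for $j>n-m+1$. Give the term $\tau^ey_1\cdots y_n$ the mixed weight $\sum_jw_{\theta_j}(y_j)-e$.

For a word $y_1\cdots y_n$, take the largest $j\le n-m+1$ with $\ell(y_j)\le\theta_j$; it exists because $\theta_1=q$. Then $\ell(y_l)\ge\theta_l$ for all $l>j$. Put $a=\ell(y_j)$ and $k=\kappa(a)$, and let $b$ be the smallest level of $y_{j+1},\dots,y_{j+k-1}$. We have $b\ge\theta_j-1/(4m)>a-1$, so $b\ge a$. The number $\theta=\min(\theta_j,b)$ lies in $[a,b]$ and differs from each of $\theta_j,\dots,\theta_{j+k-1}$ by at most $1/(4m)$.

Apply Lemma \ref{leading} with this $\theta$ to the subword $y_j\cdots y_{j+k-1}$. For any term placed in these $k$ positions, the mixed weight and the weight $w_\theta$ differ by at most $1/4$. Hence our word is an integral combination of terms whose mixed weight is smaller by at least $1/2$. It follows that the $\cO$-span $S$ of the terms of degree $n$ and non-positive mixed weight satisfies $S=\tau S$. By Nakayama's lemma the component of degree $n$ is zero.
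\end{proof}

\section{The main theorem}\label{s4}

\begin{theorem}\label{main}
Let $\K$ be an infinite field, and let $d\ge1$ and $r_2,\dots,r_m\ge0$ be integers such that
$$
\sum_{k=2}^m\left\lfloor\frac{r_k}{h^{k-1}}\right\rfloor>d-h,\qquad h=1,\dots,d.
$$
Then there is a Carnot algebra over $\K$ defined by $d$ generators and at most $r_k$ relations of degree $k$, $2\le k\le m$. There is also a finite-dimensional graded associative algebra with such a presentation.
\end{theorem}

\begin{proof}
Take $q=d$ in Section \ref{s2}. By Proposition \ref{nilp}, $\g^\tau_n=0$ for some $n$. Write the brackets of degree $n$ of the relations \eqref{rel1} with generators in a basis of the free Lie algebra over $\K$. We obtain a matrix over $\K[\tau]$ which has a non-zero minor of size $\dim\cL_n$. Substitute for $\tau$ an element of $\K$ at which this minor does not vanish. The resulting Lie algebra over $\K$ is zero in degree $n$. The associative case follows in the same way from Proposition \ref{assoc}.
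\end{proof}

\begin{corollary}\label{betti}
Let $d\ge2$ and $m\ge3$. Let $B(d,m)$ be the least value of $b_2(G)$ over all finitely generated nilpotent groups $G$ with $G/\gamma_mG\cong F_d/\gamma_mF_d$. Then
$$
c_md^m<B(d,m)\le c_m(d+1)^m.
$$
\end{corollary}

\begin{proof}
The lower bound is the inequality of Freedman, Hain and Teichner \cite{FHT}. For the upper bound, apply Theorem \ref{main} over $\mathbb Q$ with $r_k=0$ for $k<m$ and
$$
r_m=\max_{1\le h\le d}(d+1-h)h^{m-1}\le c_m(d+1)^m,
$$
and then use Proposition \ref{groups}.
\end{proof}

\section{Arbitrary fields and finite $p$-groups}\label{s5}

\begin{theorem}\label{asymp}
Let $\K$ be a field, $p$ a prime, and $\rho_2,\dots,\rho_m$ non-negative real numbers. The following conditions are equivalent.

a) $1-t+\sum_{k=2}^m\rho_kt^k>0$ for all $t>0$.

b) For all sufficiently large $d$ there is a Carnot algebra over $\K$ defined by $d$ generators and at most $\rho_kd^k$ relations of degree $k$, $2\le k\le m$.

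c) For all sufficiently large $d$ there is a finite-dimensional graded associative algebra over $\K$ with such a presentation.

d) For all sufficiently large $d$ there is a finite $p$-group with such a pro-$p$ presentation.
\end{theorem}

\begin{proof}
Each of b), c), d) implies a): given $t>0$, take a large $d>t$ and apply \eqref{gsineq} at the point $t/d$.

Assume a), and put $f(s)=\sum_k\rho_ks^{1-k}$. Taking $t=1/s$, we get $f(s)>1-s$ for $0<s\le1$. In particular some $\rho_k$ is positive, so $f(s)\to\infty$ as $s\to0$. By compactness there is $\varepsilon\in(0,1)$ with
$$
(1-\varepsilon)f(s)\ge1-s+\varepsilon,\qquad 0<s\le1.
$$
Fix an integer $q>m/\varepsilon$ and put $r_k=\lfloor(1-\varepsilon)\rho_kq^k\rfloor$. For $h=1,\dots,q$ we have
$$
\sum_k\left\lfloor\frac{r_k}{h^{k-1}}\right\rfloor
=\sum_k\left\lfloor\frac{(1-\varepsilon)\rho_kq^k}{h^{k-1}}\right\rfloor
\ge q(1-\varepsilon)f(h/q)-m>q-h.
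$$
So \eqref{cond} holds.

Given $d$, let $N=\lceil d/q\rceil$. The relations \eqref{rel2} do not involve $\tau$. By Propositions \ref{nilp} and \ref{assoc}, they define a finite-dimensional Lie algebra and a finite-dimensional associative algebra over $\K$ itself. Set $qN-d$ of the generators equal to zero. We are left with $d$ generators, and the number of relations of degree $k$ is at most
$$
r_k(N+q)^k\le(1-\varepsilon)\rho_k(d+q+q^2)^k\le(1-\varepsilon/2)\rho_kd^k
$$
for large $d$. This proves b) and c).

For d), take the Lie presentation just obtained over $\mathbb F_p$, and choose $n$ so that its component of degree $n$ is zero. Each relation of degree $k$ is a sum of commutators. Replace it by the product, in any order, of the corresponding group commutators in the free pro-$p$ group $F$ of rank $d$. This relator lies in $\gamma_kF\subset D_kF$. Add the $d$ relators $x^{p^m}$, one for each generator $x$. They lie in $D_mF$, and we count them in a degree $k$ with $\rho_k>0$. For large $d$ the bound $\rho_kd^k$ is not exceeded.

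Let $G$ be the pro-$p$ group so defined. The Lie algebra $\bigoplus_j(\gamma_jG/\gamma_{j+1}G)\otimes\mathbb F_p$ is generated by $d$ elements of degree one which satisfy our Lie relations. So it vanishes in degree $n$. Since $\gamma_nG/\gamma_{n+1}G$ is a finitely generated $\mathbb Z_p$-module, we get $\gamma_nG=\gamma_{n+1}G$, and hence $\gamma_nG=1$. A nilpotent pro-$p$ group with finite abelianization is finite.
\end{proof}

The polynomial $1-t+\rho t^m$ is positive for all $t>0$ exactly when $\rho>c_m$. Together with \eqref{koch}, this answers the first question of the Introduction.

\begin{corollary}
Let $r_p(d,m)$ be the least number of elements of $D_mF$ that define a finite quotient of the free pro-$p$ group $F$ of rank $d$. Then for every prime $p$ and every $m\ge2$
$$
\lim_{d\to\infty}\frac{r_p(d,m)}{d^m}=\frac{(m-1)^{m-1}}{m^m}.
$$
\end{corollary}

\section{Two generators and two relations}\label{s6}

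The infinite-dimensional Lie algebra $\mathfrak n_1$ of \cite{Mi}, the positive part of the affine algebra $A_1^{(1)}$, is defined by the two relations $(\operatorname{ad}e_1)^3e_2=(\operatorname{ad}e_2)^3e_1=0$. We change the second relation by a commutator of degree five.

\begin{definition}
The Lie algebra $\mathfrak a$ over $\mathbb Q$ has generators $e_1,e_2$ and relations
\begin{equation}\label{two}
[e_1,[e_1,[e_1,e_2]]]=0,\qquad [e_2,[e_2,[e_1,e_2]]]=[[e_1,e_2],[e_1,[e_1,e_2]]].
\end{equation}
\end{definition}

These relations are homogeneous for the grading $\mathfrak a=\oplus_n\mathfrak a_n$ with $e_1\in\mathfrak a_1$ and $e_2\in\mathfrak a_2$. This is the setting of Fialowski's classification \cite{Fi} of infinite-dimensional graded Lie algebras with one-dimensional components.

\begin{propos}\label{fourteen}
The Lie algebra $\mathfrak a$ is nilpotent, of dimension at most $14$.
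\end{propos}

\begin{proof}
Put $D=\operatorname{ad}e_1$, $E=\operatorname{ad}e_2$, $e_3=De_2$, $e_4=De_3$, and abbreviate $[e_i,e_j]$ to $(i,j)$. For $n\ge3$ we have $\mathfrak a_n=D\mathfrak a_{n-1}+E\mathfrak a_{n-2}$, and $\mathfrak a/\mathfrak a_{>n}$ is a central extension of $\mathfrak a/\mathfrak a_{\ge n}$ by $\mathfrak a_n$. The identities in $\mathfrak a_n$ are found by applying the derivations $D$ and $E$ to those in $\mathfrak a_{n-1}$ and $\mathfrak a_{n-2}$. The Appendix does this for $5\le n\le14$ and shows that each of these components is spanned by one element $e_n$.

For $n=15$ apply $D$ to $e_{14}=(2,12)=(5,9)=-(6,8)$ and $E$ to $e_{13}=(3,10)=(6,7)=(5,8)$. This gives
\begin{align*}
De_{14}&=(3,12)+(2,13)=(6,9)+(5,10)=-(7,8)-(6,9),\\
(2,13)&=(5,10)+(3,12)=(6,9)-(7,8)=(7,8)-(5,10).
\end{align*}
Substituting the first two expressions for $(2,13)$ in the upper line, we find $(6,9)=2(3,12)$ and $(3,12)=-2(6,9)$. So both brackets vanish, and $(2,13)=(5,10)=-(7,8)$. The last expression now gives $(2,13)=-2(2,13)$. Thus $Ee_{13}=De_{14}=0$, that is, $\mathfrak a_{15}=0$.

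The component $\mathfrak a_{16}$ is therefore spanned by $(2,14)$. Applying $D$ to $(7,8)=0$, we get $(7,9)=0$. Applying $E$ to $e_{14}=-(3,11)=(5,9)$, we get
$$
(2,14)=-(5,11)=(7,9)+(5,11).
$$
Hence $\mathfrak a_{16}=0$, and all further components vanish as well.
\end{proof}

\begin{theorem}\label{fht}
There is a finitely generated torsion-free nilpotent group $G$ with $G/\gamma_4G\cong F_2/\gamma_4F_2$ and $b_1(G)=b_2(G)=2$.
\end{theorem}

\begin{proof}
The ideal $R$ generated by the two relations \eqref{two} lies in $\cL^4$, so $[\cL,R]\subset\cL^5$. The relations are linearly independent modulo $\cL^5$. Hence $\dim R/[\cL,R]=2$, and the theorem follows from Propositions \ref{fourteen} and \ref{groups}.
\end{proof}

\begin{remark}
Since $c_4\cdot2^4=27/16$, we obtain $B(2,4)=2$ in the notation of Corollary \ref{betti}. The theorem concerns rational homology, so it is consistent with Hillman's result \cite{Hi} on presentations of groups.
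\end{remark}

\section*{Appendix. The central extensions leading to $\mathfrak a$}

The middle column of row $n$ is obtained by applying $D$ to the last column of row $n-1$ and $E$ to the last column of row $n-2$. The last column records the consequences and defines $e_n$. In every row both $De_{n-1}$ and $Ee_{n-2}=(2,n-2)$ are multiples of $e_n$.

\begin{center}
\small
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{|c|l|l|}
\hline
$n$ & identities & consequences\\
\hline
5 & first relation in \eqref{two} & $De_4=0$, \ $(2,3)=e_5$\\
\hline
6 & $De_5=(2,4)$ & $De_5=(2,4)=e_6$\\
\hline
7 & $De_6=(3,4)$; second relation in \eqref{two} & $De_6=(2,5)=(3,4)=e_7$\\
\hline
8 & $De_7=(3,5)+(2,6)=(4,4)$ & $De_7=0$, \ $(2,6)=-(3,5)=e_8$\\
\hline
9 & $De_8=(3,6)+(2,7)=-(4,5)-(3,6)$ & $(3,6)=0$\\
  & $(2,7)=E(3,4)=(3,6)-(4,5)$ & $De_8=(2,7)=-(4,5)=e_9$\\
\hline
10 & $De_9=(3,7)=-(4,6)$ & $De_9=(3,7)=-(4,6)=e_{10}$\\
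   & $(2,8)=-E(3,5)=-(3,7)$ & $(2,8)=-e_{10}$\\
\hline
11 & $De_{10}=(4,7)=-(4,7)=-(3,8)-(2,9)$ & $De_{10}=0$\\
   & $0=E(3,6)=(5,6)+(3,8)$ & $(2,9)=-(3,8)=(5,6)=e_{11}$\\
\hline
12 & $De_{11}=(3,9)+(2,10)=(5,7)$ & $(3,9)=0$\\
   & $(2,10)=E(3,7)=(5,7)+(3,9)$ & $De_{11}=(2,10)=(5,7)=e_{12}$\\
\hline
13 & $De_{12}=(3,10)=(6,7)$ & $De_{12}=(3,10)=(6,7)=e_{13}$\\
   & $(2,11)=-E(3,8)=(3,10)-(5,8)$ & $(2,11)=0$\\
   & $(2,11)=E(5,6)=(5,8)-(6,7)$ & $(5,8)=e_{13}$\\
\hline
14 & $De_{13}=(7,7)=(6,8)+(5,9)$ & $De_{13}=0$\\
   & $0=D(2,11)=(3,11)+(2,12)$ & $(2,12)=(5,9)=e_{14}$\\
   & $(2,12)=E(5,7)=(5,9)$ & $(3,11)=(6,8)=-e_{14}$\\
\hline
\end{tabular}
\end{center}

\end{document}
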